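\documentclass[a4paper]{article}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{Lemma}[theorem]{Lemma}
\newtheorem{Def}[theorem]{Definition}
\newtheorem{Prop}[theorem]{Proposition}
\newtheorem{Cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\G}{\mathcal G}
\newcommand{\D}{\mathcal D}
\newcommand{\HH}{\mathcal H}
\newcommand{\K}{\mathcal K}
\newcommand{\Sh}{\mathcal S}
\newcommand{\hh}{\mathfrak h}
\newcommand{\g}{\mathsf g}
\newcommand{\ii}{\mathrm i}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\re}{Re}

\title{Stationary open quantum spin chains and the Baik--Rains distribution}
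\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a spin $1/2$ chain that evolves under incoherent asymmetric hopping together with an arbitrary finite range Hamiltonian conserving the number of particles. The Hamiltonian need not be integrable, small or translation invariant. We prove that in the steady state the measured height function converges to the stationary KPZ fixed point. In particular, the counting statistics of the current along the characteristic line has fluctuations of order $t^{1/3}$ with the Baik--Rains law, and the density correlation has the Pr\"ahofer--Spohn scaling form. The scale factors do not depend on the Hamiltonian. The proof shows that every order of perturbation theory around the TASEP vanishes in the scaling limit, and then continues analytically in the strength of the Hamiltonian.
\end{abstract}

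\tableofcontents

\section{Introduction}

\subsection{Background}

The scaling theory of Kardar, Parisi and Zhang (KPZ) \cite{KPZ,Spohn} makes a prediction with no free parameter for a driven one dimensional system with one conserved density. In the steady state, the current integrated along the characteristic line should fluctuate on the scale $t^{1/3}$ according to the Baik--Rains distribution $F_0$ \cite{BR}. The density correlation should spread over a distance $t^{2/3}$ with the profile $f_{\rm KPZ}$ of Pr\"ahofer and Spohn \cite{PS}. Both scale factors are fixed by the susceptibility and the curvature of the flux.

This prediction has been verified for a growing list of solvable models. Ferrari and Spohn \cite{FS} treated the totally asymmetric simple exclusion process (TASEP), and Aggarwal \cite{Agg} the partially asymmetric one (ASEP) and the stochastic six vertex model. Imamura, Mucciconi and Sasamoto \cite{IMS} reached the inhomogeneous higher spin six vertex model, for small $q$, and with it several of its degenerations. The limit is now understood as a process, the KPZ fixed point \cite{MQR}, driven by the directed landscape \cite{DOV}. Convergence to it for the ASEP and the stochastic six vertex model is proved in \cite{ACH}.

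\subsection{KPZ universality, integrability and quantum dynamics}

The results just listed rest on exact formulas or on the Yang--Baxter equation, while the scaling theory refers to neither. The earlier works closest to ours remove integrability by comparison with the TASEP. Quastel and Valk\'o \cite{QV} compared resolvents and obtained the exponent $1/3$, in the sense of Laplace transforms, for finite range exclusion processes. Quastel and Sarkar \cite{QS} compared transition probabilities by means of Dirichlet forms. In the form used by Dauvergne and Zhang \cite{DZ}, their result gives the KPZ limit for non-integrable exclusion processes in a regime where these are perturbations of the TASEP.

The scaling theory does not require the system to be classical either, and KPZ behaviour in quantum chains has been studied intensively. The function $f_{\rm KPZ}$ was seen numerically in the Heisenberg chain \cite{LZP} and the exponent was measured in experiment \cite{Wei}, although the counting statistics of that closed chain disagrees with the KPZ prediction \cite{Ros}. An open chain, in which the environment drives a current, is the natural setting for the prediction in its original form. Chains that combine coherent and incoherent hopping were considered in \cite{Eis,TWV}, and a noisy chain whose mean dynamics contains the ASEP was related to the KPZ class in \cite{JKB}.

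As long as the occupation numbers follow a closed Markov process, their fluctuations are a classical problem. A Hamiltonian with hopping terms destroys this closure, and with it the couplings, the monotonicity and the exact formulas on which the classical proofs rely. We know of no earlier proof of the stationary KPZ scaling in that situation. Here we give one, for every finite range Hamiltonian that conserves the number of particles.

\subsection{The model}

Consider $N$ spins on the ring $\Z_N$, with occupation numbers $\eta_x\in\{0,1\}$. To keep track of the current we use height functions. Let $\Omega$ be the set of $h:\Z\to\Z$ such that $h(0)$ is even and
\[
h(x)-h(x-1)=2\eta_x-1
\]
for some $\eta\in\{0,1\}^{\Z_N}$. Thus $h$ consists of the spins and of a counter $h(0)$. Write $e_x$ for the indicator of $x+N\Z$.

The Hilbert space of the chain is $\ell^2(\Omega)$. An operator on the spins $x,\dots,x+R$ that conserves their particle number acts on $\ell^2(\Omega)$ with the same matrix elements, changing only the heights at $x,\dots,x+R-1$ modulo $N$. Two examples are the number operator $n_x$ and the operator $J_x=\sigma^-_x\sigma^+_{x+1}$, which moves a particle from $x$ to $x+1$. The latter replaces $h$ by $h-2e_x$ if $x$ is a local maximum of $h$, and gives zero otherwise.

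Observables evolve by $e^{t\G}$, where $\G$ is the Lindblad generator \cite{Lin}
\begin{equation}\label{gen}
\G F=\ii[H,F]+\sum_{x\in\Z_N}\Big((1+q)\D[J_x]+q\,\D[J_x^\dagger]+\gamma_x\D[n_x]\Big)F,
\end{equation}
with $\D[K]F=K^\dagger FK-\frac12\{K^\dagger K,F\}$. We assume that $H=\sum_xH_x$, where $H_x$ is self-adjoint, acts on the spins $x,\dots,x+R$ and conserves their particle number, and that
\begin{equation}\label{bounds}
\|H_x\|\le\Lambda,\qquad 0\le q\le\Lambda,\qquad 0\le\gamma_x\le\Lambda .
\end{equation}
The constants $R\ge1$ and $\Lambda$ are fixed but arbitrary. Any two different hopping rates can be brought to the form \eqref{gen} by a reflection and a change of the unit of time.

Fix a density $\rho\in(0,1)$ and let $\mu$ be the Bernoulli product measure on the spins. The initial state is
\[
\varrho=\sum_{h:\,h(0)=0}\mu(h)\,|h\rangle\langle h|,
\]
in which the spins are stationary and the counter is at zero. We measure the height function projectively at finitely many times, the first of which is $0$, and call $h_t$ the outcome at time $t$. Then $-h_t(0)/2$ is the net number of particles transferred across the bond $(0,1)$. Its law is the full counting statistics of the current \cite{EHM}.

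\subsection{Methods}

We write $\G=\G_0+V$, where $\G_0$ acts on diagonal observables as the generator of the TASEP, and interpolate by $\G_\zeta=\G_0+\zeta V$. The first step is to show that $V$ is bounded by the Dirichlet form of $\G_0$. This is a noncommutative version of the sector condition \cite{Var}, which also underlies \cite{QS}. It does not make the effect of $V$ small. It does show that the quantities of interest are bounded analytic functions of $\zeta$ near $[0,1]$, uniformly in time. By Vitali's theorem it is then enough to prove that each Taylor coefficient at $\zeta=0$ vanishes in the scaling limit.

Each coefficient pairs the gradient of an observable evolved forward in time with the gradient of one evolved backward. Both have norm of order one, but they are carried by different configurations. Under the TASEP, a change of the height at one point is remembered only if that point looks like a maximum on all scales. Under the reversed process it must look like a minimum. We express this by cutoff functions that vary slowly under every local operation. Such cutoffs almost commute with the quantum dynamics, and this lets us pass from one order of perturbation theory to the next.

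The cutoffs are constructed from the TASEP alone. We use an identity for gradients of Helffer--Sj\"ostrand type \cite{HS}, a comparison with two stationary profiles in the manner of \cite{BBS}, and the persistence exponent of Mallein and Mi{\l}o\'s \cite{MM}.

\subsection{Results}

Set $\chi=\rho(1-\rho)$ and $\ell=2\chi^{1/3}T^{2/3}$, and rescale the measured height as
\[
\hh_T(y,t)=\frac{h_{Tt}(x)-(2\rho-1)x+2\chi Tt}{2\chi^{2/3}T^{1/3}},\qquad x=\lfloor(1-2\rho)Tt+\ell y\rfloor .
\]
The \emph{stationary KPZ fixed point} is the process with $\hh(y,0)=\mathcal B(y)$ and
\[
\hh(y,t)=\sup_{u\in\R}\big(\mathcal B(u)+\mathcal L(u,0;y,t)\big).
\]
Here $\mathcal L$ is the directed landscape and $\mathcal B$ is an independent two sided Brownian motion of variance $2|y|$.

In all limits below, $T\to\infty$ and $N/T\to\infty$. The data $H,q,\gamma_x$ may depend on $T$ and $N$ in any way compatible with \eqref{bounds}. In particular, one may take the infinite volume limit first.

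\begin{theorem}\label{main}
Let $0=t_0<t_1<\dots<t_k$ and measure the height function at the times $Tt_j$. Then the processes $\hh_T(\cdot,t_j)$, $0\le j\le k$, converge jointly to $\hh(\cdot,t_j)$ in the sense of finite dimensional distributions.
\end{theorem}

The two predictions of the scaling theory follow. The first concerns the current.

\begin{Cor}\label{corBR}
For every $r\in\R$ we have $\lim\PP\big(\hh_T(0,1)\le r\big)=F_0(r)$.
\end{Cor}

The second concerns the correlation $S(x,x';t)=\Tr\big(\varrho\,n_{x'}\,e^{t\G}n_x\big)-\rho^2$. Recall from \cite{PS} that $f_{\rm KPZ}=g''/4$, where $g(y)=\E\,\hh(y,1)^2$.

\begin{Cor}\label{corS}
For all bounded intervals $I,I'$,
\[
\lim\frac1{\chi\ell}\sum_{x\in(1-2\rho)T+\ell I}\ \sum_{x'\in\ell I'}S(x,x';T)=\int_I\int_{I'}f_{\rm KPZ}(y-y')\,dy'\,dy .
\]
\end{Cor}

Our method needs the steady state. It does not treat domain wall initial states or closed chains, and it gives no rate of convergence.

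\subsection{Outline of the paper}

Section \ref{sec:gen} contains the estimates on the Lindblad generator and Section \ref{sec:tasep} the facts about the TASEP. In Section \ref{sec:loc} we locate the gradients of forward and backward solutions. The results above are proved in Section \ref{sec:asy} and illustrated in Section \ref{sec:spec}. The cutoffs are constructed in Appendix \ref{app}.

\section{The Lindblad generator}\label{sec:gen}

In this section we put the evolution in a Hilbert space and show that it is controlled by a gradient. Constants $C,c>0$ depend only on $\rho,R,\Lambda$ and on any subscripts shown.

\subsection{Observables and gradients}

For $\vartheta\in\R$, let $\HH_\vartheta$ be the Hilbert space of matrices $F(h,h')$, indexed by pairs of height functions with the same number of particles, such that $F(h+2,h'+2)=e^{2\ii\vartheta}F(h,h')$. The inner product is
\[
\langle F,G\rangle=\sum_{h:\,h(0)=0}\mu(h)\sum_{h'}\overline{F(h,h')}\,G(h,h').
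\]
Functions of $h$ are identified with diagonal matrices. All estimates below are uniform in $\vartheta$.

The inner product is a sum over pairs $(h,h')$ modulo common shifts, with a weight that depends only on the number of particles. Hence multiplication by a local number conserving operator $K$, on either side, has as adjoint the multiplication by $K^\dagger$ on the same side. With $\ad_K=[K,\cdot\,]$, direct computation gives
\begin{equation}\label{ident}
\begin{gathered}
\D[K]^*F=\D[K^\dagger]F+\tfrac12\{[K,K^\dagger],F\},\\
\D[K]+\D[K^\dagger]=-\tfrac12\big(\ad_K^*\ad_K+\ad_{K^\dagger}^*\ad_{K^\dagger}\big).
\end{gathered}
\end{equation}
Since $[J_x^\dagger,J_x]=n_x-n_{x+1}$ sums to zero, the adjoint of $\sum_x\D[J_x]$ is $\sum_x\D[J_x^\dagger]$. In particular $\G^*1=0$, so the measured spins have law $\mu$ at every time.

Put $\partial_x^+=\ad_{J_x}$ and $\partial_x^-=\ad_{J_x^\dagger}$. The \emph{gradient} $\partial F=(\partial_x^\pm F)_{x,\pm}$ belongs to the direct sum $\HH_\vartheta^\partial$ of $2N$ copies of $\HH_\vartheta$.

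Write $H_x=H_x'+\omega_xn_x$, choosing $\omega_x$ so that $H_x'$ has the same eigenvalue on the empty and on the full configuration of the sites $x,\dots,x+R$. Then $|\omega_x|\le2\Lambda$. Define
\begin{align*}
\G_0&=\sum_x\big(\D[J_x]+\ii\omega_x\ad_{n_x}+\gamma_x\D[n_x]\big),\\
V&=\sum_xV_x,\qquad V_x=\ii\ad_{H_x'}+q\D[J_x]+q\D[J_x^\dagger],
\end{align*}
and $\G_\zeta=\G_0+\zeta V$, so that $\G_1=\G$. By \eqref{ident},
\begin{equation}\label{diss}
\re\langle F,\G_0F\rangle\le-\tfrac14\|\partial F\|^2,\qquad\re\langle F,VF\rangle\le0 .
\end{equation}

Call $F$ \emph{classical} if it is supported on pairs with the same spins. It is then described by the functions $F_k(h)=F(h,h+2k)$, $k\in\Z$. On each of them $\G_0$ acts as the generator of the TASEP, in which local maxima are lowered at rate one. Likewise $\G_0^*$ acts as the generator of the reversed TASEP, in which local minima are raised. The classical matrices and their orthogonal complement are therefore both invariant under $\G_0$, and for the same reason under $\partial^*\partial$.

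For a function $F$, set $\nabla_xF(h)=F(h+2e_x)-F(h)$ if $x$ is a local minimum of $h$, and $\nabla_xF(h)=0$ otherwise. If $F$ is classical and $\theta$ is a real function of the spins other than $\eta_x,\eta_{x+1}$, then
\begin{equation}\label{clgrad}
\|\theta\,\partial_x^\pm F\|^2=\sum_k\E_\mu\big[\theta^2|\nabla_xF_k|^2\big].
\end{equation}

\subsection{The sector condition}

Call an operator on $\HH_\vartheta^\partial$ \emph{local} if it couples only components at distance at most $C$, and if each entry in row $x$ is a sum of at most $C$ maps $F\mapsto KFK'$. Here $K,K'$ are number conserving, have norm at most $C$ and act within distance $C$ of $x$. Local operators are bounded uniformly in $N$.

\begin{Lemma}\label{alg}
There are local operators $M,A_0,A_1$ such that
\begin{equation}\label{fact}
V=\partial^*M\partial,\qquad\partial\G_\zeta=\K_\zeta\partial,\qquad\text{where }\ \K_\zeta=\G_\zeta+A_0+\zeta A_1
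\end{equation}
and $\G_\zeta$ acts on $\HH_\vartheta^\partial$ componentwise. Moreover $\|F\|\le C\|\partial F\|$ for every $F$ orthogonal to the classical matrices.
\end{Lemma}

\begin{proof}
Let $B$ be an arc of bounded length and $\mathcal A$ the algebra of number conserving operators on its spins. The finite dimensional $C^*$-algebra $\mathcal A\otimes\mathcal A^{\rm op}$ acts on $\HH_\vartheta$ by left and right multiplication. Let $\mathcal I$ be its left ideal generated by the $\partial_y^\pm$ for the bonds $(y,y+1)$ in $B$. These objects depend only on the length of $B$, so all coefficients below are uniformly bounded.

We claim that $\ad_K\in\mathcal I$ if $K\in\mathcal A$ has the same eigenvalue on the empty and the full configuration. By the Leibniz rule it suffices to show that $K$ lies in the unital algebra generated by the $J_y,J_y^\dagger$. That algebra contains the differences $n_y-n_{y+1}$, which separate any two configurations except the empty and the full one. So it contains the projection on each other configuration. Multiplying these projections by the $J_y,J_y^\dagger$ produces all matrix units in the sectors of intermediate particle number, and the claim follows.

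The identity $2\D[K]F=K^\dagger[F,K]+[K^\dagger,F]K$ shows that $\D[J_y]$ and $\D[J_y^\dagger]$ belong to $\mathcal I$. Thus $V_x$ and $V_x^*$ belong to $\mathcal I$ when $B$ contains the support of $V_x$. A left ideal in a finite dimensional $C^*$-algebra is generated by an orthogonal projection $P\in\mathcal I$. We get $V_x=P^*V_xP$, and writing $P=\sum a_y^\pm\partial_y^\pm$ gives the first identity in \eqref{fact}.

All but boundedly many terms $X$ of $\G_0$ and $V$ commute with $\partial_x^\pm$. For the others we need $[\partial_x^\pm,X]\in\mathcal I$, for a suitable $B$. This is clear if $X\in\mathcal I$. The remaining terms are multiples of $\ad_{n_y}$ and of $\D[n_y]=-\frac12\ad_{n_y}^2$, and for them it holds because $[\partial_x^\pm,\ad_{n_y}]$ is a multiple of $\partial_x^\pm$. This proves the second identity.

Finally, let $\eta\ne\eta'$ have the same number of particles. Then $\eta-\eta'$ is not constant, so for some $x$ the map $\ad_{n_x-n_{x+1}}$ multiplies the corresponding entries of $F$ by a nonzero integer. For $F$ orthogonal to the classical matrices, the claim above now gives
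\[
\|F\|^2\le\sum_x\|\ad_{n_x-n_{x+1}}F\|^2\le C\|\partial F\|^2 .\qedhere
\]
\end{proof}

\begin{Lemma}\label{energy}
There is $r_0\in(0,1)$, depending only on $R$ and $\Lambda$, such that for all $\zeta$ in
\[
U=\{\zeta\in\mathbb C:\operatorname{dist}(\zeta,[0,1])<r_0\}
\]
we have
\[
\|e^{s\G_\zeta}\|\le1,\qquad\int_0^\infty\|\partial e^{s\G_\zeta}F\|^2ds\le4\|F\|^2,\qquad\|e^{s\K_\zeta}\|\le e^{Cs}.
\]
The first two bounds also hold for $\G_\zeta^*$.
\end{Lemma}

\begin{proof}
Take $r_0\|M\|\le\frac18$. By \eqref{diss} and \eqref{fact}, $\re\langle F,\G_\zeta F\rangle\le-\frac18\|\partial F\|^2$ for $\zeta\in U$. Differentiating $\|e^{s\G_\zeta}F\|^2$ gives the first two bounds, and the same applies to the adjoint. The third follows because $A_0+\zeta A_1$ is bounded.
\end{proof}

\subsection{Cutoffs}

\begin{Def}
A \emph{cutoff} is a function $\theta$ of finitely many spins with values in $[0,1]$. It does not depend on $\eta_0,\eta_1$, is nondecreasing in $\eta_y$ for $y\ge2$, and is nonincreasing in $\eta_y$ for $y\le-1$. Write $\theta_x$ for its translate by $x$ and put
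\[
\Lip(\theta)=\sum_y\sup_\eta|\theta(\eta^{y,y+1})-\theta(\eta)|+\sup_\eta|\theta_1(\eta)-\theta_0(\eta)|,
\]
where $\eta^{y,y+1}$ is $\eta$ with the spins at $y$ and $y+1$ exchanged. We call $\theta$ a $\delta$-\emph{cutoff} if $\Lip(\theta)\le\delta$ and $\mu(\theta\ne1)\le\delta$.
\end{Def}

The monotonicity says that $\theta$ increases when the height function is made more like a valley around $0$. The product of a $\delta'$-cutoff and a $\delta''$-cutoff is a $(\delta'+\delta'')$-cutoff. For large $N$, a cutoff acts on $\HH_\vartheta^\partial$ by multiplying the components at $x$ on the left by $\theta_x$.

\begin{Lemma}\label{comm}
For a local operator $A$ and $\zeta\in U$,
\[
\|[\theta,A]\|\le C\Lip(\theta),\qquad\|[\theta,e^{s\K_\zeta}]\|\le Cse^{Cs}\Lip(\theta).
\]
\end{Lemma}

\begin{proof}
A number conserving operator $K$ on a bounded arc connects only configurations that differ by boundedly many exchanges inside the arc. So $\|[\theta_x,K]\|$ is at most $C\|K\|$ times the part of the sum defining $\Lip(\theta_x)$ that comes from this arc. Right multiplications commute with $\theta_x$. Summing over the terms of $\G_\zeta$ gives $\|[\theta_x,\G_\zeta]\|\le C\Lip(\theta)$. For a local $A$ we use
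\[
\theta_xA_{xy}-A_{xy}\theta_y=[\theta_x,A_{xy}]+A_{xy}(\theta_x-\theta_y).
\]
This proves the first bound and shows that $\|[\theta,\K_\zeta]\|\le C\Lip(\theta)$. The second bound follows from Duhamel's formula.
\end{proof}

\section{The TASEP}\label{sec:tasep}

We now collect what is needed about the classical process, on the line and on the ring. Different initial conditions are always run with the same Poisson clocks.

\subsection{Variational formula and known asymptotics}

When the clock at $x$ rings, $h(x)$ is replaced by $\max\{h(x-1),h(x+1)\}-1$. Equivalently, $h(v)$ is replaced by $\max_u\big(h(u)-|u-v|-2\cdot\mathbf 1_{u=v=x}\big)$. Composing these maps gives the familiar formula
\begin{equation}\label{var}
h_t(v)=\max_u\big(h_0(u)+\Sh_t(u,v)\big),
\end{equation}
where $\Sh_t(u,\cdot)$ is the evolution of the wedge $-|u-\cdot|$. Each elementary kernel is symmetric in $u$ and $v$. Reversing the clocks in time therefore shows that $\Sh_t$ has the law of its transpose. On the line, the order between particle configurations is preserved, so
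\begin{equation}\label{quad}
\Sh_t(u,v')-\Sh_t(u,v)\le\Sh_t(u',v')-\Sh_t(u',v)\qquad(u\le u',\ v\le v').
\end{equation}
For the reversed TASEP, \eqref{var} holds with $-h$ in place of $h$.

We use four known results about the TASEP on $\Z$.

\begin{itemize}
\item[(T1)] Started from $\mu$ with $h_0(0)=0$, the rescaled height $\hh_T$ converges to $\hh$ in finite dimensional distributions \cite{MQR,ACH}. The limit $\hh(0,1)$ has distribution function $F_0$ \cite{FS}.
\item[(T2)] Started from $\mu$, $\Var\big(h_t(\lfloor(1-2\rho)t\rfloor)-h_0(0)\big)\le Ct^{2/3}$ for $t\ge1$ \cite{BS}.
\item[(T3)] For $\kappa,\epsilon>0$, the probability that $|\Sh_\tau(0,x)+\tau/2+x^2/(2\tau)|>\tau^{1/3+\epsilon}$ decays faster than any power of $\tau$, uniformly in $|x|\le(1-\kappa)\tau$. This is the tail bound of \cite{LR}, read through the correspondence of \cite{Joh}.
\item[(T4)] For any two densities there is a translation invariant, jointly stationary pair $\eta^-\le\eta^+$ with Bernoulli marginals, such that $(\eta^-_x)_{x>0}$ and $(\eta^+_x)_{x\le0}$ are independent. Indeed, by \cite{Ang,FM} one may take for $\eta^+$ the services and for $\eta^-$ the departures of a queue that runs from right to left.
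\end{itemize}

\subsection{Evolution of gradients}

Let $P_\tau$ be the semigroup of the TASEP on the ring. If $x$ is a local minimum of $h$, let $h_\tau$ and $h^x_\tau$ be the evolutions of $h$ and $h+2e_x$, and set
\[
m^N_\tau(x,\eta)=\frac12\sum_{v=1}^N\E\big[h^x_\tau(v)-h_\tau(v)\big].
\]
This is the expected number of sites at which the perturbation is visible at time $\tau$. We set $m_\tau^N=0$ if $x$ is not a local minimum.

\begin{Lemma}\label{grad}
For every cutoff $\theta$ and every function $F\in\HH_\vartheta$,
\[
\sum_x\E_\mu\big[\theta_x^2|\nabla_xP_\tau F|^2\big]\le\sup_{x,\eta}\big(\theta_x^2\,m^N_\tau(x,\eta)\big)\sum_x\E_\mu|\nabla_xF|^2 .
\]
\end{Lemma}

\begin{proof}
Regard $\nabla F$ as a function on the pairs $(h,x)$ for which $x$ is a local minimum of $h$. Compare the local maxima of $h$ with those of $h+2e_x$. They agree at distance at least two from $x$. The second function has one at $x$ and none at $x\pm1$. Hence $\nabla\G_0F=Q\nabla F$, where
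\[
Qw(h,x)=\sum_{y\ne x\pm1}\big(w(h-2e_y,x)-w(h,x)\big)-w(h,x)+\sum_{y=x\pm1}w(h-2e_y,y)
\]
and both sums run over local maxima $y$ of $h$.

The off-diagonal entries of $Q$ are nonnegative. In the column of $(h,x)$, their sum is the number of local minima of $h+2e_x$, and the diagonal entry is minus the number of its local maxima. On a ring these numbers are equal. So $e^{\tau Q}$ is a nonnegative kernel whose columns sum to one. It commutes with vertical shifts and preserves the number of particles. It therefore preserves the integral $\sum_x\E_\mu$ of shift invariant functions.

Applying $\nabla P_\tau=e^{\tau Q}\nabla$ to $\frac12\sum_{v=1}^Nh(v)$ gives $e^{\tau Q}1=m_\tau^N$. By the Cauchy--Schwarz inequality,
\[
|\nabla P_\tau F|^2\le m^N_\tau\;e^{\tau Q}|\nabla F|^2 .
\]
Multiply by $\theta_x^2$ and integrate.
\end{proof}

The next statement says that $m^N_\tau$ is small on typical configurations, in a way that is stable under local changes. It is proved in Appendix \ref{app}.

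\begin{Prop}\label{cut}
For every $\delta>0$ there are $\tau\ge1/\delta$ and a $\delta$-cutoff $\theta$ such that $\theta_x\,m^N_\tau(x,\cdot)\le\delta$ for all $x$ and all sufficiently large $N$.
\end{Prop}

\section{Localization of gradients}\label{sec:loc}

The aim of this section is to find cutoffs that nearly annihilate the gradient of a forward solution and nearly preserve that of a backward solution.

\subsection{Forward solutions}

\begin{Lemma}\label{step}
For every $\delta>0$ there are $\tau>0$ and a $\delta$-cutoff $\theta$ such that, for large $N$ and all $F\in\HH_\vartheta$,
\[
\|\theta\,\partial e^{\tau\G_0}F\|\le\delta\|\partial F\| .
\]
\end{Lemma}

\begin{proof}
Write $F=F'+F''$, with $F'$ classical and $F''$ orthogonal to the classical matrices. Then $\|\partial F\|^2=\|\partial F'\|^2+\|\partial F''\|^2$. Take $\tau$ and $\theta$ from Proposition \ref{cut} with a parameter $\delta'\le\delta$. By \eqref{clgrad} and Lemma \ref{grad},
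\[
\|\theta\,\partial e^{\tau\G_0}F'\|^2\le\delta'\|\partial F'\|^2 .
\]
By \eqref{diss} and the last assertion of Lemma \ref{alg}, $\|e^{s\G_0}F''\|\le Ce^{-cs}\|\partial F''\|$. For any $G$, Lemma \ref{energy} gives
\[
\|\partial e^{\G_0}G\|\le e^C\min_{0\le s\le1}\|\partial e^{s\G_0}G\|\le 2e^C\|G\| .
\]
Hence $\|\partial e^{\tau\G_0}F''\|\le Ce^{-c\tau}\|\partial F''\|$. As $\tau\ge1/\delta'$, it remains to take $\delta'$ small.
\end{proof}

For $F\in\HH_\vartheta$ with $\|F\|\le1$, expand
\[
e^{s\G_\zeta}F=\sum_{k\ge0}\zeta^kG^{(k)}_s,\qquad u_s^{(k)}=\partial G_s^{(k)} .
\]
By Lemma \ref{energy} and Cauchy's estimate,
\begin{equation}\label{uk}
\int_0^\infty\|u^{(k)}_s\|^2ds\le C_k .
\end{equation}

\begin{Prop}\label{forward}
For every $k\ge0$ and $\delta>0$ there are a $\delta$-cutoff $\theta$ and numbers $s_*,N_*$ such that
\[
\int_{s_*}^\infty\|\theta u^{(i)}_s\|^2ds\le\delta^2\qquad\text{for all }0\le i<k .
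\]
This holds for all $N\ge N_*$, all data satisfying \eqref{bounds}, all $\vartheta$ and all $F$ with $\|F\|\le1$.
\end{Prop}

\begin{proof}
We use induction on $k$. For $k=0$, take $\theta=1$. Assume the statement for $k$. Choose $\tau$ and $\theta'$ from Lemma \ref{step} with a parameter $\delta'$. Then choose $\theta''$ and $s_*$ from the induction hypothesis with a parameter $\delta''$, and put $\theta=\theta'\theta''$.

Expand $e^{\tau\K_\zeta}=\sum_j\zeta^jB_j$. By Lemmas \ref{energy} and \ref{comm} and Cauchy's estimate,
\[
\|B_j\|\le C_{j,\tau},\qquad\|[\theta'',B_j]\|\le C_{j,\tau}\,\delta''.
\]
The coefficient of $\zeta^k$ in the identity $\partial e^{(s+\tau)\G_\zeta}F=e^{\tau\K_\zeta}\partial e^{s\G_\zeta}F$ reads
\[
u^{(k)}_{s+\tau}=\partial e^{\tau\G_0}G^{(k)}_s+\sum_{i<k}B_{k-i}\,u_s^{(i)} .
\]
In the first term we use $\theta\le\theta'$ and Lemma \ref{step}. In the others we use $\theta\le\theta''$ and commute $\theta''$ through $B_{k-i}$. This gives
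\[
\|\theta u^{(k)}_{s+\tau}\|\le\delta'\|u_s^{(k)}\|+C_{k,\tau}\sum_{i<k}\Big(\|\theta''u_s^{(i)}\|+\delta''\|u_s^{(i)}\|\Big).
\]
By \eqref{uk} and the induction hypothesis, the norm of the right hand side in $L^2([s_*,\infty))$ is at most $C_k\delta'+C_{k,\tau}\delta''$. We first take $\delta'$ small, which fixes $\tau$, and then $\delta''$ small. The bounds for $i<k$ persist because $\theta\le\theta''$. So the statement holds for $k+1$, with $s_*+\tau$ in place of $s_*$.
\end{proof}

\subsection{Backward solutions}

Let $\E^*_h$ denote expectation for the reversed TASEP on the ring started from $h$.

\begin{Def}
Fix an integer $K\ge1$. A function $\Phi$ is \emph{admissible} at scale $T$ if
\[
\Phi(h)=\E^*_h\exp\Big(\ii\sum_{l=1}^K\vartheta_l\,h_{s_l}(y_l)\Big),\qquad|\vartheta_l|\le KT^{-1/3},\quad0\le s_l\le KT,\quad y_l\in\Z .
\]
\end{Def}

Such a function belongs to $\HH_\vartheta$ with $\vartheta=\sum_l\vartheta_l$, and $\|\Phi\|\le1$. The function $\Phi_s=e^{s\G_0^*}\Phi$ is obtained by replacing each $s_l$ with $s_l+s$.

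\begin{Prop}\label{backward}
Let $\theta$ be a fixed $\delta$-cutoff. Uniformly in admissible $\Phi$, as $T\to\infty$ and $N/T\to\infty$,
\[
\sup_{s\ge0}\|\partial\Phi_s\|^2\le C_KT^{-2/3},\qquad\int_0^{KT}\|(1-\theta)\partial\Phi_s\|^2ds\le C_K\delta+o(1).
\]
\end{Prop}

\begin{proof}
For the reversed process $h_s(y)=\min_u\big(h(u)-\Sh_s(u,y)\big)$. All the terms in this minimum have the same parity. So raising a local minimum $x$ of $h$ raises $h_s(y)$ by $2$ if every minimizer lies in $x+N\Z$, and leaves it unchanged otherwise. Let $p_s(x,y)$ be the probability of the former event, viewed as a function of the spins. It vanishes unless $x$ is a local minimum, because $\Sh_s(\cdot,y)$ is $1$-Lipschitz. We have $\sum_xp_s(x,y)\le1$ and
\begin{equation}\label{major}
|\nabla_x\Phi_s|\le2KT^{-1/3}\sum_lp_{s+s_l}(x,y_l).
\end{equation}
Together with \eqref{clgrad}, this proves the first bound.

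Let $t=2KT$ and start the reversed process from $\mu$. When a local minimum $x$ is raised at time $s$, the martingale $\E^*_{h_s}[h_{t-s}(y)]$ jumps by $2p_{t-s}(x,y)$. Computing its quadratic variation gives
\begin{equation}\label{qv}
4\int_0^t\sum_x\E_\mu\big[p_s(x,y)^2\big]ds=\E_\mu\Var\big(h_t(y)\mid h_0\big)\le C_KT^{2/3}.
\end{equation}
For the inequality, replace the ring by the line, at a cost that is exponentially small in $T$ by the finite speed of propagation. Then subtract from $h_t(y)$ the initial height at the foot of the characteristic through $y$, and apply (T2).

Next let $I$ be the arc of half length $C_KT$ centered at $y$, with $C_K$ large. Outside an event of probability $e^{-cT}$ that depends only on the clocks, the heights $h_s(y)$, $s\le t$, are determined by the initial heights and the clocks in the middle half of $I$. Construct $\Sh^I$ from the clocks in $I$ only. Let $\bar p_s(x,y)$ be the probability that $x$ is the unique minimizer of $h(u)-\Sh^I_s(u,y)$ over $u\in I$. The events in question are disjoint for different $x$, so
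\[
\sum_x|p_s(x,y)-\bar p_s(x,y)|\le2e^{-cT}.
\]

The function $\bar p_s(x,y)$ is nondecreasing in each difference $h(u)-h(x)$. It is thus nondecreasing in $\eta_u$ for $u>x$ and nonincreasing in $\eta_u$ for $u\le x$. The function $(1-\theta_x)^2$ has the opposite monotonicity. Both depend only on the spins in a proper arc of the ring. By the Harris inequality for the product measure $\mu$,
\[
\E_\mu\big[(1-\theta_x)^2\,\bar p_s(x,y)^2\big]\le\delta\,\E_\mu\big[\bar p_s(x,y)^2\big].
\]
Sum over $x$, integrate in $s$, and use \eqref{clgrad}, \eqref{major} and \eqref{qv}.
\end{proof}

\section{Asymptotics along the characteristic line}\label{sec:asy}

We first compare the quantum evolution with the classical one, and then deduce the results of the Introduction.

\subsection{Comparison with the TASEP}

The adjoint $\G^*$ generates the evolution of states. The next theorem says that a large scale perturbation of the steady state evolves, up to an error that vanishes in norm, as it does under the TASEP.

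\begin{theorem}\label{compare}
Fix $K$. Uniformly in admissible $\Phi$, in $0\le t\le KT$ and in the data satisfying \eqref{bounds},
\[
\big\|e^{t\G^*}\Phi-e^{t\G_0^*}\Phi\big\|\longrightarrow0\qquad\text{as }T\to\infty,\ N/T\to\infty .
\]
\end{theorem}

\begin{proof}
Take any sequence of such $T,N,t,\Phi$ and data, and any sequence of $F\in\HH_\vartheta$ with $\|F\|\le1$. Put
\[
\psi(\zeta)=\big\langle\Phi,(e^{t\G_\zeta}-e^{t\G_0})F\big\rangle .
\]
We must show that $\psi(1)\to0$. By Lemma \ref{energy}, $\psi$ is analytic and bounded by $2$ on the fixed connected set $U$, and $\psi(0)=0$. By Vitali's theorem it is enough to show that each Taylor coefficient at $0$ tends to zero.

By Duhamel's formula and \eqref{fact}, the coefficient of $\zeta^{k+1}$ is
\[
\psi_{k+1}=\int_0^t\big\langle\partial\Phi_{t-s},Mu_s^{(k)}\big\rangle\,ds .
\]
Given $\delta\in(0,1)$, take $\theta$ and $s_*$ from Proposition \ref{forward}, applied with $k+1$. By \eqref{uk} and the first bound of Proposition \ref{backward}, the times $s\le s_*$ contribute $O(s_*^{1/2}T^{-1/3})$. For $s>s_*$ we write
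\[
\langle\partial\Phi,Mu\rangle=\langle(1-\theta)\partial\Phi,Mu\rangle+\langle\partial\Phi,M\theta u\rangle+\langle\partial\Phi,[\theta,M]u\rangle .
\]
We integrate in $s$ and use the Cauchy--Schwarz inequality, with \eqref{uk} and the bound $\int_0^\infty\|\partial\Phi_s\|^2ds\le4$ of Lemma \ref{energy}. The first term is at most $C_{k,K}\sqrt\delta+o(1)$ by Proposition \ref{backward}. The second is at most $C\delta$ by Proposition \ref{forward}. The third is at most $C_k\delta$ by Lemma \ref{comm}. Thus $\limsup|\psi_{k+1}|\le C_{k,K}\sqrt\delta$, and $\delta$ is arbitrary.
\end{proof}

\subsection{The KPZ limit}

\begin{proof}[Proof of Theorem \ref{main}]
Up to a deterministic phase, a joint characteristic function of the rescaled heights has the form $\E\prod_{j=0}^k\phi_j(h_{Tt_j})$, where
\[
\phi_j(h)=\exp\Big(\ii\sum_l\vartheta_{j,l}\,h(x_{j,l})\Big),\qquad\vartheta_{j,l}=O(T^{-1/3}).
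\]
Let $\Pi$ be the orthogonal projection on the diagonal matrices, which describes the effect of a measurement. With $s_j=T(t_j-t_{j-1})$, put
\[
F_k=\phi_k,\qquad F_{j-1}=\phi_{j-1}\,\Pi\,e^{s_j\G}F_j .
\]
Each $F_j$ lies in one of the spaces $\HH_\vartheta$ and has norm at most one. If $\vartheta$ is the sum of all the $\vartheta_{j,l}$, then
\[
\E\prod_j\phi_j(h_{Tt_j})=\Tr(\varrho F_0)=\big\langle e^{\ii\vartheta h(0)},F_0\big\rangle .
\]

Replace $e^{s_j\G}$ by $e^{s_j\G_0}$ successively for $j=1,\dots,k$. Taking adjoints of the factors already replaced, we see that the $j$th replacement changes the value by $\langle\Phi,(e^{s_j\G}-e^{s_j\G_0})F_j\rangle$. Here $\Phi$ is obtained from $e^{\ii\vartheta h(0)}$ by alternately multiplying by $\bar\phi_i$ and applying $e^{s_{i+1}\G_0^*}$. By the Markov property, $\Phi$ is admissible for a fixed $K$. So each change tends to zero by Theorem \ref{compare}.

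After the last replacement we have the same characteristic function for the TASEP on the ring. Since $N/T\to\infty$, it differs by $o(1)$ from the one on the line, and (T1) completes the proof.
\end{proof}

Corollary \ref{corBR} follows from Theorem \ref{main} and (T1).

\begin{proof}[Proof of Corollary \ref{corS}]
Since $\varrho$ and $n_{x'}$ are diagonal, $S(x,x';T)$ is the covariance of the spins measured at $(x,T)$ and $(x',0)$. Let $X_T$ be the increment of $\hh_T(\cdot,1)$ over $I$, and $X'_T$ that of $\hh_T(\cdot,0)$ over $I'$. As $(\chi^{2/3}T^{1/3})^2=\chi\ell/2$, the expression in the statement equals $\frac12\E[X_TX_T']+o(1)$.

At each of the two times the measured spins have law $\mu$. So $X_T$ and $X_T'$ have bounded fourth moments, and by Theorem \ref{main} the expectation converges to the corresponding one for $\hh$. Stationarity gives $\E\big(\hh(y,1)-\hh(y',0)\big)^2=g(y-y')$. By polarization the limit of $\E[X_TX_T']$ is $\frac12\int_I\int_{I'}g''(y-y')\,dy'\,dy$, which proves the claim.
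\end{proof}

\section{Specializations}\label{sec:spec}

The basic example is the XXZ chain
\[
H=\sum_x\big(\sigma^1_x\sigma^1_{x+1}+\sigma^2_x\sigma^2_{x+1}+\Delta\,\sigma^3_x\sigma^3_{x+1}\big),
\]
with incoherent hopping at rates $p_+>p_-\ge0$. Let $\mathsf Q_t$ be the measured number of particles transferred across a bond at half filling, and put $T=(p_+-p_-)t$. Corollary \ref{corBR} reads
\[
\lim\PP\Big(\mathsf Q_t\ge\frac T4-\frac{r\,T^{1/3}}{2^{4/3}}\Big)=F_0(r).
\]
This holds for every $\Delta$ and for arbitrarily small $p_+-p_-$, with or without dephasing.

The formula is unchanged if one adds interactions of longer range that break integrability. It is also unchanged by bounded random fields or couplings of any strength, and then it holds for every realization of the disorder. When $H=0$ the measured heights are those of the ASEP, and Theorem \ref{main} reduces to results of \cite{Agg,ACH}.

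\appendix
\section{Construction of cutoffs}\label{app}

Here we prove Proposition \ref{cut}. We work with the TASEP on $\Z$ and write $\g=\Sh_\tau(0,\cdot)$. Given spins $\eta$, replace $(\eta_0,\eta_1)$ by $(1,0)$ and let $\hat h$ be the resulting height function with $\hat h(0)=0$. Set
\[
f_z(y)=\hat h(y)+\g(z+y)-\g(z),\qquad
\tilde m_\tau(\eta)=\E\sum_z\exp\Big(-\sum_{0<|y|\le4\tau}|y|^{-6/5}f_z(y)_+\Big).
\]
The outer sum runs over the local maxima $z$ of $\g$, and the expectation is over the clocks.

\begin{Lemma}\label{small}
As $\tau\to\infty$, $\tilde m_\tau\to0$ in $\mu$-probability.
\end{Lemma}

\begin{proof}[Proof of Proposition \ref{cut}]
By \eqref{var} and parity, the analogue of $m^N_\tau(0,\eta)$ on the line is
\[
\sum_v\PP\big(\hat h(u)+\Sh_\tau(u,v)<\Sh_\tau(0,v)\ \text{ for all }u\ne0\big)=\sum_z\PP\big(f_z(y)<0\ \text{ for all }y\ne0\big).
\]
The equality uses the symmetry of $\Sh_\tau$ and translation invariance. The conditions at $y=\pm1$ force $z$ to be a local maximum of $\g$, so this sum is at most $\tilde m_\tau$. The set where the two coupled height functions differ grows at rate at most one on each side. Hence $m^N_\tau(0,\eta)\le\tilde m_\tau(\eta)+o(1)$ as $N\to\infty$, uniformly in $\eta$.

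The function $\tilde m_\tau$ depends on finitely many spins and is nonincreasing in $\hat h$. An exchange at a bond $(y,y+1)$ with $|y|\ge2$ changes only $\hat h(y)$, and so changes $\log\tilde m_\tau$ by at most $2|y|^{-6/5}$. The other exchanges and the unit translation change $\hat h$ by a bounded amount in the supremum norm. As $\sum|y|^{-6/5}<\infty$, we get $\Lip(\log\tilde m_\tau)\le C$, uniformly in $\tau$. Therefore
\[
\theta=\min\big\{1,\ (-1-\lambda^{-1}\log\tilde m_\tau)_+\big\}
\]
is a cutoff with
\[
\Lip(\theta)\le C/\lambda,\qquad\theta\,\tilde m_\tau\le e^{-\lambda},\qquad\mu(\theta\ne1)\le\mu\big(\tilde m_\tau>e^{-2\lambda}\big).
\]
Take $\lambda$ large, then $\tau$ large using Lemma \ref{small}, and finally $N$ large.
\end{proof}

The proof of Lemma \ref{small} uses the following theorem of Mallein and Mi{\l}o\'s \cite{MM}. If $B_1,B_2$ are independent standard Brownian motions, there is a deterministic $\alpha>1/2$ such that, almost surely as $t\to\infty$,
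\begin{equation}\label{mm}
\PP\big(B_1(s)+B_2(s)\le1\ \text{ for all }s\le t\ \big|\ B_1\big)=t^{-\alpha+o(1)} .
\end{equation}
The strict inequality $\alpha>1/2$ is what makes $\tilde m_\tau$ small.

\begin{proof}[Proof of Lemma \ref{small}]
Fix $\alpha'\in(\frac12,\min\{\alpha,1\})$ and a small $\epsilon>0$. Put
\[
a=2\rho-1,\qquad Z=\tau^{2/3+\epsilon},\qquad\beta=\tau^{-1/3+2\epsilon},\qquad r=\tau^{2/3-6\epsilon}.
\]
We write w.o.p.\ (with overwhelming probability) when the probability of failure decays faster than any power of $\tau$. The expected number of local maxima of $\g$ outside $[-2\tau,2\tau]$ is exponentially small. The remaining $O(\tau)$ terms of $\tilde m_\tau$ are at most one. So we may restrict to events that hold w.o.p., at a cost that is $o(1)$ in $L^1(\mu)$.

\emph{Step 1: only the points $z$ with $|z-a\tau|\le Z$ contribute.}
Let $\bar\g(x)=\g(x)+ax+(1-a^2)\tau/2$. We use (T3) for $|x|\le(1-\kappa)\tau$, with $\kappa<(1-|a|)/2$, and the bound $\g(x)\le-|x|$ for the other $x$. This shows that w.o.p.
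\begin{equation}\label{parab}
\begin{aligned}
\bar\g(x)&\le-c\,(x-a\tau)^2/\tau+\tau^{1/3+\epsilon}&&\text{for }|x|\le2\tau,\\
\bar\g(x)&\ge-(x-a\tau)^2/(2\tau)-\tau^{1/3+\epsilon}&&\text{for }|x-a\tau|\le c\tau .
\end{aligned}
\end{equation}
Also, w.o.p., $|\hat h(y)-ay|\le|y|^{1/2}\log\tau$ for all $|y|\le4\tau$.

Suppose that $|z|\le2\tau$ and $d=|z-a\tau|>Z$. Take $c'$ small. For all $y$ with $|z+y-a\tau|\le c'd$, these bounds give $f_z(y)\ge c'd^2/\tau$. The sum in the exponent of $\tilde m_\tau$ is then at least $c\,d^{9/5}/\tau\ge c\,\tau^{1/5}$, and such $z$ are negligible.

\emph{Step 2: comparison with two independent random walks.}
Let $b^\pm$ be the height functions of the stationary pair in (T4) with mean slopes $-a\pm\beta$, run with the same clocks as $\g$. Let $|v-a\tau|\le2Z$. In formula \eqref{var} for $b^\pm_\tau(v)$ it suffices, w.o.p., to consider $|u-v|\le2\tau$. Indeed, beyond that range $\Sh_\tau(u,v)=-|u-v|$, and $b_0^\pm$ is $1$-Lipschitz.

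Apply \eqref{parab} to $x\mapsto\Sh_\tau(v-x,v)$, with $a\mp\beta$ in place of $a$, together with the same random walk bound as above for $b_0^\pm$. We find that w.o.p.\ there is a maximizer within distance $Z$ of $v-a\tau\pm\beta\tau$. Since $\beta\tau\gg Z$, it is negative for $b^-$ and positive for $b^+$. By \eqref{quad}, for $|z-a\tau|\le Z$ and $0\le y\le r$,
\[
\g(z+y)-\g(z)\ge b^-_\tau(z+y)-b^-_\tau(z),\qquad
\g(z-y)-\g(z)\ge b^+_\tau(z-y)-b^+_\tau(z).
\]
By (T4), the two right hand sides are independent random walks $W_+(y)$ and $W_-(y)$, whose laws do not depend on $z$. They are also independent of $\eta$. Hence, up to an error that is $o(1)$ in $L^1(\mu)$,
\begin{equation}\label{prod}
\tilde m_\tau\le3Z\,\pi_+\pi_-,\qquad
\pi_\pm=\E\Big[\exp\Big(-\sum_{y=1}^{\lfloor r\rfloor}y^{-6/5}\big(\hat h(\pm y)+W_\pm(y)\big)_+\Big)\ \Big|\ \eta\Big].
\end{equation}

\emph{Step 3: the bound on $\pi_\pm$.}
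The two cases are alike. Let $X(y)=\hat h(y)+W_+(y)$, a random walk with drift $-\beta$ after its first step. We obtain $W_+$ from a walk of slope $-a$ by turning each upward step down with probability $O(\beta)$. We then apply the strong approximation of \cite{KMT} separately to that walk and to $\hat h$, which have the same variance $4\chi$. This gives independent Brownian motions $B_1,B_2$, with $(\eta,B_1)$ independent of $(W_+,B_2)$, such that w.o.p.\ for all $y,y'\le r$,
\[
X(y)\ge2\sqrt\chi\,\big(B_1(y)+B_2(y)\big)-C\beta y-\log^3\tau,\qquad|X(y)-X(y')|\le|y-y'|^{1/2}\log\tau .
\]

The event that the sum in the exponent of $\pi_+$ exceeds $\log^2\tau$ contributes a negligible amount. Suppose that the sum is at most $\log^2\tau$ and that $X(y)=w>0$. Then $X\ge w/2$ on at least $w^2/(4\log^2\tau)$ sites of $[1,y]$, and so $w^3\le8y^{6/5}\log^4\tau$. Since also $\beta y\le y^{1/2}\tau^{-\epsilon}$ for $y\le r$, the process $B=B_1+B_2$ must satisfy, w.o.p.,
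\[
B(s)\le s^{1/2-\epsilon}\qquad\text{for }\tau^{\epsilon/2}\le s\le r .
\]

Let $r_j=r^{(1-\epsilon)^j}$ and let $j_*$ be the first index with $r_{j_*}\le\tau^\epsilon$. This index does not depend on $\tau$, and $r_{j_*}\ge\tau^{\epsilon/2}$. W.o.p., $|B(r_j)|\le r_j^{1/2}\log\tau$ for all $j\le j_*$. The last display then implies, for each $j<j_*$,
\[
B(s)-B(r_{j+1})\le2r_{j+1}^{1/2}\log\tau\qquad\text{for }r_{j+1}\le s\le r_j .
\]
Given $B_1$, these $j_*$ events are independent. By Brownian scaling and \eqref{mm}, the conditional probability of the $j$th one is $(r_j/r_{j+1})^{-\alpha+o(1)}$, where $o(1)$ tends to zero in probability. Their product is $(r/r_{j_*})^{-\alpha+o(1)}$. Therefore, with probability tending to one,
\[
\pi_\pm\le\tau^{-\alpha'(2/3-7\epsilon)} .
\]
Inserted in \eqref{prod}, this gives the exponent $\frac23+\epsilon-2\alpha'(\frac23-7\epsilon)$, which is negative for small $\epsilon$.
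\end{proof}

\end{document}
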